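\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\logit}{logit}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}

\title{Optimal Coalitions for Biasing Boolean Functions\\ and Collective Coin-Flipping Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kahn, Kalai and Linial showed that $O(n/\log n)$ players can bias any Boolean function of $n$ fair bits, and Ajtai and Linial constructed functions that withstand $\Omega(n/\log^2 n)$ players. We close this gap: $O(n/\log^2 n)$ players always suffice, over every product distribution and every alphabet.

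We also determine the optimal resilience of $r$-round coin-flipping protocols. With one-bit messages it is $\Theta(n/(\log n)^{2/(2r-1)})$. This holds for each fixed $r$ when arbitrary product distributions are allowed, and uniformly in $r$ for fair bits. In particular, with one fair bit per round, $\Theta(\log\log n)$ rounds are necessary and sufficient to withstand a coalition of linear size. With messages of unrestricted length the optimal resilience is $\Theta(n/(\log^{(r)}n)^2)$, so the $(\log^* n+O(1))$-round protocols of Russell--Zuckerman and Feige are optimal up to an additive constant.

The main tool is that every subset of the cube with small boundary supports a measure of small relative entropy that satisfies a logarithmic Sobolev inequality with an absolute constant.
\end{abstract}

\section{Introduction}

How many of $n$ players must be corrupted in order to dictate the result of a collective coin flip? We study this question in the full information model of Ben-Or and Linial~\cite{BL}. In each of $r$ rounds every player broadcasts a message, drawn independently from a prescribed distribution on a finite set. The outcome is a Boolean function of all the messages. A \emph{coalition} is a set of players, chosen in advance together with a target $b\in\{0,1\}$. In every round its members pick their messages after seeing those of the other players. A protocol is \emph{$\eps$-resilient against coalitions of size $\ell$} if no coalition of at most $\ell$ players obtains its target with probability at least $1-\eps$.

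For one round of fair bits, Kahn, Kalai and Linial~\cite{KKL} proved that some coalition of size $O_\eps(n/\log n)$ succeeds. Ajtai and Linial~\cite{AL} gave functions that are resilient against $\Omega_\eps(n/\log^2 n)$ players, and the gap between these bounds has remained open. Filmus, Hambardzumyan, Hatami, Hatami and Zuckerman~\cite{FHHHZ} obtained $O_\eps(n\log\log n/\log n)$ for bits with arbitrary biases. For arbitrary alphabets, Chattopadhyay and Gurumukhani~\cite{CG} recently proved the bound $O_\eps(n/\sqrt{\log n})$, which settled a conjecture of Friedgut~\cite{F04}. Friedgut~\cite{F26} then improved it to $O(n/(\eps\log n))$. Our first theorem shows that the Ajtai--Linial function is optimal in all of these settings.

\begin{theorem}\label{thm:single}
Let $n\ge2$ and $0<\eps\le1/2$, and let $\Omega$ be a product of $n$ finite probability spaces. For every $f\colon\Omega\to\{0,1\}$, some coalition of size $O\bigl(\frac{n\log(1/\eps)}{\log^2 n}\bigr)$ obtains one of the two outcomes with probability at least $1-\eps$.
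\end{theorem}

The standard discretization (see~\cite{CG}) extends this to Borel functions on $[0,1]^n$.

For several rounds the gaps were much wider. Extending a theorem of Russell, Saks and Zuckerman~\cite{RSZ}, the main result of~\cite{FHHHZ} biases any $r$-round protocol with one-bit messages, over any product distribution, using $O_\eps(n(\log^*n)^2/\log^{(4r)}n)$ players. Here $\log^{(r)}$ is the $r$-fold iterated logarithm. For fair bits, Chattopadhyay, Gurumukhani, Ringach and Servedio~\cite{CGRS} improved the bound to $O(n/\log^{(r)}n)$, and constructed protocols resilient against $\Omega(n/(\log n\,(\log^{(r)}n)^2))$ players. The correct order lies strictly between the two.

\begin{theorem}[One-bit messages]\label{thm:bits}
Let $0<\eps<1/2$, $n\ge3$ and $r\ge1$, and put $L=n/(\log n)^{2/(2r-1)}$.
\begin{itemize}
\item[(a)] Over any product distribution, no protocol $f\colon(\{0,1\}^n)^r\to\{0,1\}$ is $\eps$-resilient against coalitions of size $C_\eps rL$. Over the uniform distribution, size $C_\eps L$ suffices.
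\item[(b)] Over the uniform distribution, some such protocol is $\eps$-resilient against coalitions of size $c_\eps L$.
\end{itemize}
\end{theorem}

For messages of unrestricted length, we know of no earlier $o(n)$ bound even for two rounds. This problem is raised in the concluding section of~\cite{FHHHZ}. The bounds of~\cite{RSZ,CGRS} require fewer than $\log^{(i)}n$ bits per player in round $i$.

\begin{theorem}[Arbitrary messages]\label{thm:long}
Let $0<\eps<1/2$ and $\log^{(r)}n\ge1$, and put $L=n/(\log^{(r)}n)^2$.
\begin{itemize}
\item[(a)] No $r$-round protocol is $\eps$-resilient against coalitions of size $C\log(1/\eps)L$.
\item[(b)] Some $r$-round protocol is $\eps$-resilient against coalitions of size $c_\eps L$.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:long}(b) is a routine combination of known constructions, included to show that (a) is tight. Solving for $r$ in the two theorems gives the following.

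\begin{corollary}
Fix $0<\eps<1/2$ and a sufficiently small $\beta>0$. The least number of rounds of a protocol that is $\eps$-resilient against $\beta n$ players is $\Theta(\log\log n)$ if each message is one fair bit, and $\log^*n\pm O(1)$ if messages are unrestricted.
\end{corollary}

In the first case the previous bounds were $\log^*n-O(1)$~\cite{CGRS} and $O(\log n)$~\cite{RZ,Feige}. In the second case the upper bound is due to~\cite{RZ,Feige}.

\paragraph{Influences}
We use the notation of~\cite{FHHHZ}. Let $B_S(x)$ be the set of points that agree with $x$ outside $S$, and let $I_S^b(f)=\Pr_x[b\in f(B_S(x))]$. For a protocol $f$ with several rounds, let $f_y$ be the protocol that remains after first-round messages $y$. The success probability of $S$ is then
\begin{equation}\label{eq:recursion}
I_S^b(f)=\E_x\max_{y\in B_S(x)}I_S^b(f_y).
\end{equation}
It is increasing in $S$. We write $S\sim\Bin(p)$ if $S$ contains each player independently with probability $p$.

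\paragraph{The second logarithm}
The bound of~\cite{KKL} on the influence of a single variable is tight, so we work with sets of variables. Suppose that a balanced function has total influence $K$. We show that by controlling $n^{c}$ variables, and biasing the others by $n^{-c'}$, one can make some variable pivotal with probability about $\exp(-O(K/\log n))$. If $K$ is a small multiple of $\log^2n$, this gain is much larger than its cost. On the other hand, an equilibrium of a zero-sum game between two opposing coalitions turns any resilient function into one for which no such gain is possible.

\paragraph{Larger ranges}
As in~\cite{FHHHZ}, the passage to several rounds in Theorem~\ref{thm:long} goes through functions with many values.

\begin{theorem}\label{thm:range}
Let $n,\eps,\Omega$ be as in Theorem~\ref{thm:single}, and let $M\ge2$. For every $f\colon\Omega\to[M]$ there are $b\in[M]$ and a set $S$ of size $O\bigl(\frac{n\log^2(M/\eps)}{\log^2n}\bigr)$ with $I_S^b(f)\ge1-\eps$.
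\end{theorem}

\begin{example}
Each player names a uniform element of $[2n]$, and $f$ is the least element that nobody names. If $|S|\le n/2$, then $I_S^b(f)\le e^{-1/4}$ for every $b$. So for small $\eps$ the bound must become linear by $M=2n$.
\end{example}

\paragraph{Paper organization}
Section~\ref{sec:single} proves Theorem~\ref{thm:single}, Section~\ref{sec:range} proves Theorem~\ref{thm:range}, and Section~\ref{sec:multi} proves Theorems~\ref{thm:bits} and~\ref{thm:long}. Section~\ref{sec:end} lists what remains open. Logarithms are natural unless a base is shown.

\section{Single Round Case: Proof of Theorem~\ref{thm:single}}\label{sec:single}

As in~\cite{CGRS,F26}, our coalitions consist of a random set and a few chosen players. Put
\[
J^b_{p,k}(f)=\max_{|U|\le k}\ \E_{S\sim\Bin(p)}I^b_{S\cup U}(f).
\]
The later sections need a statement that does not involve $n$, and that allows different budgets for the two outcomes.

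\begin{theorem}\label{thm:core}
There are absolute constants $c,k_0>0$ with the following property. Let $k\ge k_0$ and $k^{-1/20}\le\gamma\le\beta\le1$, and put $\Lambda=\log_2(2\beta/\gamma)$. Then every Boolean function $f$ on a product of finite probability spaces satisfies
\[
\bigl(1-J^1_{\beta,k}(f)\bigr)\bigl(1-J^0_{\gamma,k}(f)\bigr)\le4\exp\bigl(-c\beta\Lambda^{-1}\log^2k\bigr).
\]
\end{theorem}

\subsection{Sets of Small Energy}

Consider $\{-1,1\}^N$ with the uniform measure. For a function $\psi$, let $\psi^{\oplus j}(x)$ be its value at $x$ with bit $j$ flipped, and let
\[
\cE(\psi)=\sum_j\E(\psi-\psi^{\oplus j})^2.
\]
For $\{0,1\}$-valued $\psi$ this is the total influence. Write $\Ent(h)=\E[h\log h]-\E h\log\E h$. We use the logarithmic Sobolev inequality~\cite{Gross,DS} in the following form: under \emph{any} product measure on the cube,
\begin{equation}\label{eq:lsi}
\Ent(\psi^2)\le\tfrac12\sum_j\E(\psi-\psi^{\oplus j})^2.
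\end{equation}

\begin{definition}
A set $A\subseteq\{-1,1\}^N$ has \emph{energy at most $K$} if some nonzero $\psi$ that vanishes outside $A$ satisfies $\cE(\psi)\le K\E\psi^2$.
\end{definition}

Minimizers of energy minus entropy are a classical device in the study of logarithmic Sobolev inequalities; see Rothaus~\cite{Rothaus}. We minimize under a constraint on the support.

\begin{lemma}[Key lemma]\label{lem:key}
If $A$ has energy at most $K$, then there is a probability measure $\nu$ on $A$ whose density $\rho$ satisfies $\cE(\sqrt\rho)\le4K$ and $\Ent(\rho)\le2K$, and such that for every real function $u$,
\begin{equation}\label{eq:key}
\Ent_\nu(u^2)\le8\sum_j\E\bigl[\min(\rho,\rho^{\oplus j})\,(u-u^{\oplus j})^2\bigr].
\end{equation}
\end{lemma}

\begin{proof}
Let $T(a,b)=(a-b)^2/(a+b)$, with $T(0,0)=0$. It lies between $(\sqrt a-\sqrt b)^2$ and $2(\sqrt a-\sqrt b)^2$. Among the probability densities that vanish outside $A$, let $\rho$ minimize the continuous functional
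\[
F(\rho)=\sum_j\E T(\rho,\rho^{\oplus j})-\Ent(\rho).
\]
Testing on $\psi^2/\E\psi^2$ gives $F(\rho)\le2K$. By~\eqref{eq:lsi}, $F(\rho)\ge\frac12\cE(\sqrt\rho)\ge\Ent(\rho)$. This proves the first two bounds.

For $a+b>0$ and $h,h'>0$ we have the identity
\[
T(ah,bh')=\left[ah+bh'-\frac{4ab(bh+ah')}{(a+b)^2}\right]+\frac{4a^2b^2(h-h')^2}{(a+b)^2(ah+bh')}.
\]
The bracket is linear in $(h,h')$. The last term is at most
\[
4\min(a,b)\frac{(h-h')^2}{h+h'}\le8\min(a,b)(\sqrt h-\sqrt{h'})^2.
\]
Now let $h$ be a positive function with $\E_\nu h=1$. Since $\Ent(\rho h)=\E_\nu[h\log\rho]+\Ent_\nu(h)$, we can write
\[
F(\rho h)=L(h)+R(h)-\Ent_\nu(h),
\]
where $L$ is linear, and $R(h)$ lies between $0$ and the right side of~\eqref{eq:key} for $u=\sqrt h$. Along the line $h_s=1+s(h-1)$, both $R(h_s)$ and $\Ent_\nu(h_s)$ are $O(s^2)$. As $s=0$ is an interior minimum, $L(h)=L(1)=F(\rho)$. Hence $F(\rho h)\ge F(\rho)$ says that $\Ent_\nu(h)\le R(h)$. This is~\eqref{eq:key} for positive normalized $u$. The general case follows by scaling, continuity, and passing to $|u|$.
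\end{proof}

\subsection{Making a Bit Pivotal}

A distribution on $\{-1,1\}^N$ is a \emph{$(W,\eta)$-source} if $|\E[x_i\mid x_{<i}]|\le\eta$ for all $i\notin W$. Outside $W$ this is the condition of Santha and Vazirani~\cite{SV}. Falik and Samorodnitsky~\cite{FS} proved the KKL inequality by applying~\eqref{eq:lsi} to martingale differences. We apply~\eqref{eq:key} in the same way to the conditional biases of $\nu$ itself.

\begin{lemma}\label{lem:boost}
Let $A$ have energy at most $K$, and let $0<\eta\le e^{-2}$. There are a set $W$ with $|W|\le4K/\eta^3$ and a $(W,\eta)$-source $\pi$ such that $\pi(A)\ge\exp(-256K/\log(1/\eta))$.
\end{lemma}

\begin{proof}
Take $\nu$ and $\rho$ from Lemma~\ref{lem:key}. Let $b_i=\E_\nu[x_i\mid x_{<i}]$, with $b_i=0$ on prefixes of measure zero. Let $\rho_i=\E[\rho\mid x_{\le i}]$, so that $\rho_i=\rho_{i-1}(1+x_ib_i)$. For $b,b'\in[-1,1]$,
\[
\tfrac12\sqrt{(1+b)(1+b')}+\tfrac12\sqrt{(1-b)(1-b')}\le1-\tfrac18(b-b')^2.
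\]
Fix $j$ and put $a_i=\E(\rho_i\rho_i^{\oplus j})^{1/2}$. For $i>j$, conditioning on $x_{<i}$ gives
\[
\E\bigl[\min(\rho,\rho^{\oplus j})(b_i-b_i^{\oplus j})^2\bigr]\le\E\bigl[(\rho_{i-1}\rho_{i-1}^{\oplus j})^{1/2}(b_i-b_i^{\oplus j})^2\bigr]\le8(a_{i-1}-a_i).
\]
For $i\le j$ the left side is zero. So its sum over $i$ is at most $8(1-a_N)=4\E(\sqrt\rho-\sqrt{\rho^{\oplus j}})^2$. Summing over $j$ and using~\eqref{eq:key},
\begin{equation}\label{eq:entsum}
\sum_i\Ent_\nu(b_i^2)\le32\,\cE(\sqrt\rho)\le128K.
\end{equation}

The relative entropy of a sign of mean $b$ with respect to a fair sign lies between $b^2/2$ and $b^2$. By the chain rule, the numbers $v_i=\E_\nu b_i^2$ therefore sum to at most $2\Ent(\rho)\le4K$. Let $W=\{i:v_i>\eta^3\}$. For $i\notin W$ with $v_i>0$, the integrand in $\Ent_\nu(b_i^2)=\E_\nu[b_i^2\log(b_i^2/v_i)-b_i^2+v_i]$ is nonnegative, and so
\[
\Ent_\nu(b_i^2)\ge\tfrac12\log(1/\eta)\,\E_\nu\bigl[b_i^2\,1_{|b_i|>\eta}\bigr].
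\]
Let $\pi$ give $x_i$ the conditional mean $b_i$ if $i\in W$ or $|b_i|\le\eta$, and mean $0$ otherwise. By the chain rule and~\eqref{eq:entsum},
\[
\KL(\nu\|\pi)\le\sum_{i\notin W}\E_\nu\bigl[b_i^2\,1_{|b_i|>\eta}\bigr]\le\frac{256K}{\log(1/\eta)}.
\]
Since $\nu(A)=1$, Jensen's inequality gives $\pi(A)\ge\exp(-\KL(\nu\|\pi))$.
\end{proof}

\begin{proposition}\label{prop:pivot}
Let $g\colon\{-1,1\}^N\to\{0,1\}$ be nonconstant with $\cE(g)\le K\Var(g)$, and let $0<\eta\le e^{-2}$. There are a set $W$ with $|W|\le8K/\eta^3+1$, a bit $i\in W$ and a $(W,\eta)$-source $\pi$ such that
\[
\Pr_\pi[g\ne g^{\oplus i}]\ge K^{-1}\exp\bigl(-512K/\log(1/\eta)\bigr).
\]
\end{proposition}

\begin{proof}
Let $d_i=\E[g\mid x_{\le i}]-\E[g\mid x_{<i}]$. These functions have disjoint Fourier supports, so $\sum_i\E d_i^2=\Var(g)$ and $\sum_i\cE(d_i)=\cE(g)$. Moreover $|d_i|$ depends only on $x_{<i}$, and
\[
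2|d_i|\le\Pr[g\ne g^{\oplus i}\mid x_{<i}].
\]
In particular $\sum_i\E|d_i|\le K\Var(g)/2$. Put $\psi_i=(|d_i|-\frac1{2K})_+$. Then $\psi_i^2\ge d_i^2-|d_i|/K$, so $\sum_i\E\psi_i^2\ge\Var(g)/2$. Also $\sum_i\cE(\psi_i)\le\cE(g)\le K\Var(g)$. Hence for some $i$, the set $A=\{x_{<i}:|d_i|>\frac1{2K}\}$ has energy at most $2K$ in $\{-1,1\}^{i-1}$.

Apply Lemma~\ref{lem:boost} to $A$, add $i$ to $W$, and extend the source by fair bits. Given any prefix in $A$, bit $i$ is pivotal with probability at least $1/K$.
\end{proof}

\subsection{Finishing the Proof}

The path of measures used below is an asymmetric version of the one in~\cite{F26}. The encoding by binary digits goes back to~\cite{BKKKL,F04}.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Take $c=10^{-7}$ and $k$ large.

\smallskip\noindent\textbf{Step 0: monotonicity.}
We recall the standard compression. Discard the points of probability zero, and view $f$ as a step function on $[0,1)^n$. For each $i$ in turn, replace the set $\{f=1\}$ on every line in direction $i$ by the top interval of the same measure. This preserves monotonicity in the earlier directions. If $i\in S$, it leaves $I_S^b$ unchanged. If $i\notin S$, it cannot increase $I_S^b$, because a union of sets with given measures is smallest when the sets are nested.

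We may thus assume that $f$ is increasing on $(\Sigma,\lambda)^n$, where $\Sigma$ is a finite chain with least element $\bot$ and greatest element $\top$. Write $h^{W\to\top}(x)$ for the value of $h$ after the coordinates of $x$ in $W$ are set to $\top$, and similarly for $\bot$.

Put $\eps=1-J^1_{\beta,k}(f)$, $\delta=1-J^0_{\gamma,k}(f)$ and $\Delta=\log(4/(\eps\delta))$. Suppose for a contradiction that
\begin{equation}\label{eq:contra}
\Delta<c\beta\Lambda^{-1}\log^2k.
\end{equation}
Let $\lambda_0$ produce $\bot$ with probability $\gamma$, and a sample of $\lambda$ otherwise. Let $\lambda_1$ produce $\top$ with probability $\beta$, and a sample of $\lambda$ otherwise. Put $\lambda_t=(1-t)\lambda_0+t\lambda_1$, and write $\E_t$, $\Pr_t$, $\Var_t$ for the measure $\lambda_t^n$. For a nonempty proper initial segment $H\subset\Sigma$, the mass $\lambda_t(H)$ decreases at the constant rate $\sigma(H)=\gamma+(\beta-\gamma)\lambda(H)$. Since $\lambda_t(H)\le\gamma+\lambda(H)$,
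\begin{equation}\label{eq:speed}
\sigma(H)\ge\gamma\qquad\text{and}\qquad\sigma(H)\ge\beta\lambda_t(H)/2.
\end{equation}
Set $s=\sqrt k$, $R=\lceil k^{1/20}\rceil$ and $G=\{0,1/R,\dots,1\}$.

\smallskip\noindent\textbf{Step 1: a function that small sets cannot move.}
For $P,Q\subseteq[n]$, let $f_{P,Q}(x)$ be the value of $f$ after setting $P$ to $\top$ and $Q\setminus P$ to $\bot$. Consider the zero-sum game in which the maximizer picks $P$, the minimizer picks $Q$, and the payoff is
\[
\frac1{R+1}\sum_{t\in G}\E_tf_{P,Q}-\frac{|P|}s+\frac{|Q|}s.
\]
Let $P,Q$ be independent random sets forming a mixed equilibrium. Comparison with the empty set shows that $|P|,|Q|\le s$ always. Define the increasing function $\phi=\E_{P,Q}f_{P,Q}$. For every $W$,
\[
\phi^{W\to\top}\le\E_{P,Q}f_{P\cup W,Q}\qquad\text{and}\qquad\phi^{W\to\bot}=\E_{P,Q}f_{P,Q\cup W}.
\]
Neither side gains by adding $W$ to its set. So the nonnegative numbers $\E_t[\phi^{W\to\top}-\phi^{W\to\bot}]$ have average at most $2|W|/s$ over $t\in G$, and
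\begin{equation}\label{eq:flat}
\E_t[\phi^{W\to\top}-\phi^{W\to\bot}]\le4R|W|/s\qquad\text{for all $W$ and all $t\in G$.}
\end{equation}

\smallskip\noindent\textbf{Step 2: $\phi$ is far from constant.}
The sets $X(U)=\{x:f^{U\to\top}(x)=0\}$ decrease with $U$, and $\Pr_1[X(U)]\ge\eps$ whenever $|U|\le k$. Starting from $U=\emptyset$, repeatedly add a set of size at most $s$, as long as this multiplies $\Pr_1[X(U)]$ by less than $5/6$. Since $(6\Delta+2)s\le k$, the process stops within $6\Delta$ steps.

For the final $U$, the function $f_{P,Q}$ vanishes on $X(U\cup P)$, which carries at least $5/6$ of the measure of $X(U)$. Thus $\E_1[\phi\mid X(U)]\le1/6$. By Markov's inequality, and by the symmetric argument with $\bot$ and $\lambda_0$,
\begin{equation}\label{eq:ends}
\Pr\nolimits_1[\phi>1/3]\le1-\eps/2,\qquad\Pr\nolimits_0[\phi>2/3]\ge\delta/2.
\end{equation}

\smallskip\noindent\textbf{Step 3: a level set.}
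Let $\theta_t=(2-t)/3$, $a(t)=\Pr_t[\phi>\theta_t]$, and $\logit a=\log\frac a{1-a}$. The function $a$ is nondecreasing, and $\logit a(1)-\logit a(0)\le\Delta$ by~\eqref{eq:ends}. Choose consecutive points $t_-<t_+$ of $G$ between which $\logit a$ grows by at most $\Delta/R$. Then also $a(t_+)-a(t_-)\le\Delta/R$.

Let $g$ be the indicator of $\phi>(\theta_{t_-}+\theta_{t_+})/2$. On $[t_-,t_+]$ we have $a(t_-)\le\E_tg\le a(t_+)$. By the mean value theorem, some $t$ in the middle third of this interval satisfies
\begin{equation}\label{eq:deriv}
\tfrac{d}{dt}\E_tg\le3\Delta\Var_t(g).
\end{equation}
Fix this $t$, and note that $\Var_t(g)>0$.

The threshold of $g$ is at distance $1/(6R)$ from $\theta_{t_\pm}$. So if $g^{W\to\top}=1$, then either $\phi>\theta_{t_+}$ or $\phi^{W\to\top}-\phi>1/(6R)$. Likewise, if $g^{W\to\bot}=0$, then either $\phi\le\theta_{t_-}$ or $\phi-\phi^{W\to\bot}>1/(6R)$. By~\eqref{eq:flat} and Markov's inequality,
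\begin{equation}\label{eq:upper}
\E_{t_+}g^{W\to\top}-\E_{t_-}g^{W\to\bot}\le\Delta/R+48R^2|W|/s\qquad\text{for all $W$.}
\end{equation}

\smallskip\noindent\textbf{Step 4: a small set that moves $g$.}
Let $m$ be large. Generate each coordinate as a nondecreasing function of a uniform number in $[0,1)$ with $m$ binary digits, so that its law $\lambda'$ satisfies $|\lambda'(H)-\lambda_t(H)|\le2^{-m}$ for all initial segments $H$. This turns $g$ into a function $\tilde g$ of $nm$ fair bits. Order the bits by player, most significant digit first.

On a line where $g$ is nonconstant with zero set $H$, digit $j$ is pivotal with probability at most $2\min(\lambda'(H),2^{-j})$. With $\ell=\lceil\log_2(\beta/\gamma)\rceil\le\Lambda$, the sum over $j$ is at most
\[
2\ell\lambda'(H)+2\gamma/\beta\le6\Lambda\sigma(H)/\beta+o(1)\qquad(m\to\infty),
\]
by~\eqref{eq:speed}. The same line contributes $\sigma(H)$ to $\frac d{dt}\E_tg$. So~\eqref{eq:deriv} gives $\cE(\tilde g)\le18\Lambda\Delta\beta^{-1}\Var_t(g)+o(1)$. By~\eqref{eq:contra}, for large $m$,
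\[
\cE(\tilde g)\le K\Var(\tilde g),\qquad\text{where }K=20c\log^2k.
\]

Apply Proposition~\ref{prop:pivot} with $\eta=\gamma/(6R)$, which lies between $k^{-1/10}/12$ and $k^{-1/20}$. Let $W$ be the set of players who own one of the selected bits. Then $|W|=O(Kk^{3/10})$.

Consider a player outside $W$, and condition on the bits of all earlier players. Whether its value lies in $H$ is decided by comparing its digits with those of a threshold, up to the first disagreement. With fair digits, digit $j$ is read with probability at most $2^{1-j}$. Coupling $\pi$ with fair digits fails with probability at most $\eta/2$ per digit read. Hence the conditional probability of $H$ under $\pi$ differs from $\lambda_t(H)$ by at most $\eta+2^{-m}\le\gamma/(3R)$.

By~\eqref{eq:speed}, the conditional law of this player is stochastically between $\lambda_{t_-}$ and $\lambda_{t_+}$. Coupling the players one at a time gives
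\[
\E_{t_+}g^{W\to\top}-\E_{t_-}g^{W\to\bot}\ge\E_\pi[g^{W\to\top}-g^{W\to\bot}]\ge K^{-1}e^{-512K/\log(1/\eta)}\ge K^{-1}k^{-1/40}.
\]
The middle inequality holds because the pivotal bit belongs to a player in $W$. But~\eqref{eq:upper} bounds the left side by $O(k^{-1/20}\log^2k)$. For large $k$ this is a contradiction.
\end{proof}

\begin{corollary}\label{cor:asym}
There is a constant $C$ with the following property. Let $n\ge C$, $0<\eps,\delta\le1/2$ and $n^{-1/40}\le\gamma\le\beta\le1$, and suppose that
\[
\beta\log^2n\ge C\log(2\beta/\gamma)\log(1/(\eps\delta)).
\]
Then every $f\colon\Omega\to\{0,1\}$ has either a set $S$ with $|S|\le3\beta n$ and $I_S^1(f)\ge1-\eps$, or a set $S$ with $|S|\le3\gamma n$ and $I_S^0(f)\ge1-\delta$.
\end{corollary}

\begin{proof}
With $k=\sqrt n$, the product in Theorem~\ref{thm:core} is at most $\eps\delta/4$. So its first factor is at most $\eps/2$, or its second is at most $\delta/2$. A set drawn from $\Bin(p)$ has size at most $2pn$ with probability at least $1/2$, and conditioning on this event at most doubles the failure probability. Finally, $k\le\gamma n$.
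\end{proof}

Theorem~\ref{thm:single} follows by taking $\delta=\eps$ and $\gamma=\beta=2C\log(1/\eps)/\log^2n$. If $n$ is bounded or $\beta>1$, take all the players.

\section{The Larger Range: Proof of Theorem~\ref{thm:range}}\label{sec:range}

The asymmetry of Corollary~\ref{cor:asym} implies that a value which cannot be forced can be prevented by a much smaller coalition. We show that such coalitions can act simultaneously, so that all the values are prevented at once.

Let $\beta=C'\log^2(M/\eps)/\log^2n$ for a large constant $C'$. We may assume that $\beta\le1/6$, and hence that $M/\eps\le n^{1/\sqrt{C'}}$. Put
\[
\delta=\frac1{4M},\qquad t=\lceil4M\log(2/\eps)\rceil,\qquad\gamma=\frac\beta{tM}.
\]
For large $C'$, Corollary~\ref{cor:asym} applies with errors $\eps/2$ and $\delta$. Suppose that $I_S^b(f)<1-\eps$ for all $b$ and all $|S|\le6\beta n$. Let $\mathcal J$ be the family of sets of size at most $3M\gamma n$.

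Fix $b$ and any distribution of a random set $J\in\mathcal J$. Define a Boolean function $g$ by setting $g(x)=1$ exactly when $\Pr_J[b\in f(B_J(x))]\ge\delta$. Suppose that $I_S^1(g)\ge1-\eps/2$ for some $|S|\le3\beta n$. The union of $S$ with $t$ independent copies of $J$ has size at most $6\beta n$. Its expected influence on $f$ towards $b$ is at least $1-\eps/2-(1-\delta)^t\ge1-\eps$, contrary to our assumption.

So the corollary gives a set $W$ with $|W|\le3\gamma n$, and a map $\tau$ with $\tau(x)\in B_W(x)$, such that $\Pr_x[g(\tau(x))=0]\ge1-\delta$. Consequently
\[
\Pr_{x,J}[b\in f(B_J(\tau(x)))]\le2\delta.
\]
There are finitely many pairs $(W,\tau)$. By the minimax theorem, there is a random pair $(W_b,\tau_b)$ such that
\[
\Pr_{x,\tau_b}[b\in f(B_J(\tau_b(x)))]\le2\delta\qquad\text{for every }J\in\mathcal J.
\]

Draw $x$ and these $M$ pairs independently. The set $J_b=\bigcup_{b'\ne b}W_{b'}$ belongs to $\mathcal J$ and is independent of $(x,\tau_b)$. Since $2\delta M<1$, there is an outcome in which $b\notin f(B_{J_b}(\tau_b(x)))$ for all $b$. Let $y$ agree with $\tau_b(x)$ on $W_b\setminus J_b$ for each $b$, and with $x$ elsewhere. Then $y\in B_{J_b}(\tau_b(x))$ for every $b$. So $f(y)\ne b$ for every $b$, which is impossible. \qed

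\section{Multi-Round Protocols: Proofs of Theorems~\ref{thm:bits} and~\ref{thm:long}}\label{sec:multi}

\subsection{Long Messages}

Filmus et al.~\cite{FHHHZ} label each first-round message by a coalition and a target that succeed in the remaining rounds, and then force the label. We do the same. Since Theorem~\ref{thm:range} allows any alphabet, we can treat a group of players as a single player, and this keeps the number of labels small.

\begin{proof}[Proof of Theorem~\ref{thm:long}(a)]
We may assume that $\log^{(r)}n$ exceeds a large constant and that $\log(1/\eps)\le(\log^{(r)}n)^2$, since otherwise we can take all the players. Put $N_r=n$ and $N_\ell=\lfloor\sqrt{\log N_{\ell+1}}\rfloor$. Downward induction gives $N_\ell\ge(\log^{(r-\ell)}n)^{1/3}$, so $\log N_1\ge\frac13\log^{(r)}n$. For each $\ell$, fix a partition of $[n]$ into $N_\ell$ groups of size at most $2n/N_\ell$.

We construct families $\mathcal C_\ell$ of at most $2^{N_1+\dots+N_\ell}\le4^{N_\ell}$ coalitions, such that every $\ell$-round protocol $f$ has $I_S^b(f)\ge1-(1-2^{-\ell})\eps$ for some $S\in\mathcal C_\ell$ and some $b$. By Theorem~\ref{thm:single}, we can take for $\mathcal C_1$ the unions of $O(N_1\log(1/\eps)/\log^2N_1)$ groups of the first partition.

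Given an $(\ell+1)$-round protocol $f$, label each first-round message $y$ by a pair $(S,b)\in\mathcal C_\ell\times\{0,1\}$ that works for $f_y$. Apply Theorem~\ref{thm:range} to this labeling, viewed as a function of $N_{\ell+1}$ groups, with error $2^{-\ell-1}\eps$. Here $\log(2^{\ell+1}M/\eps)=O(N_\ell)$. So some label $(S,b)$ is forced by a union $T$ of groups with
\[
|T|=O(nN_\ell^2/\log^2N_{\ell+1})=O(n/N_\ell^2).
\]
By~\eqref{eq:recursion}, $S\cup T$ works for $f$. Let $\mathcal C_{\ell+1}$ consist of all unions $S\cup T$ of this form. The sets added after the first step have total size $O(n/N_1^2)$. Hence the members of $\mathcal C_r$ have size $O(n\log(1/\eps)/\log^2N_1)$.
\end{proof}

\subsection{One-Bit Messages}

\paragraph{The induction of Russell, Saks and Zuckerman.}
Suppose that a random coalition wins the later rounds with probability $e^{-D}$. In~\cite{RSZ} one fixes such a coalition, and steers the first round into the set of messages on which it wins. That set has measure about $e^{-D}$. We show that the steering needs only $D^{O(1/\beta)}$ chosen players, in addition to a random set of density $\beta$.

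\paragraph{Reusing the random set.}
A fresh random set in every round costs a factor of $r$. For fair bits we avoid this cost by making the steered message independent of almost all of the random set, which can then be used again.

\medskip
For $z\in\{0,1,*\}^n$, let $z^S$ be the result of replacing the coordinates in $S$ by stars. Write $z\preceq z'$ if $z'=z^S$ for some $S$. Let $\mu_p$ be the law of $x^S$ for uniform $x$ and $S\sim\Bin(p)$. For a random $z$, put
\[
\cD_z(u)=\sum_j\E\bigl(u(z)-u(z^{\{j\}})\bigr)^2.
\]

\begin{proposition}\label{prop:steer}
Let $0<s,\eta\le1/2$ and $D\ge1$, and let $A\subseteq\{0,1\}^n$ have uniform measure at least $e^{-D}$. There are a fixed set $W$ with $|W|\le(D/\eta)^{C/s}$ and a random tuple $(x,R,y,S)$ such that:
\begin{itemize}
\item[(i)] $x$ is uniform, and $R\sim\Bin(s+\eta)$ is independent of $x$;
\item[(ii)] $y\in A$, and $S\sim\Bin(s)$ is independent of $y$;
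\item[(iii)] with probability at least $1-\eta$, both $S\subseteq R\cup W$ and $y\in B_{R\cup W}(x)$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $q=2^{-m}\in(\eta/8,\eta/4]$. Let $A^*$ be the set of strings in $\{0,1,*\}^n$ that can be completed to a point of $A$.

\smallskip\noindent\textbf{Step 1: a measure on $A^*$.}
Let $v$ be uniform on $A$. Let $\rho_0$ be the density, with respect to $\mu_q$, of $v^Q$ for $Q\sim\Bin(q)$. With $H$ denoting Shannon entropy, put
\[
d(p)=\E_{T\sim\Bin(1-p)}\bigl[|T|\log2-H(v_T)\bigr],\quad\text{so that}\quad-d'(p)=\sum_j\E_T\bigl[\log2-H(v_j\mid v_{T\setminus j})\bigr].
\]
The last expression is nonincreasing in $p$. Since $d(0)\le D$ and $d\ge0$, it follows that $-d'(q)\le D/q$. If $z_j\ne*$, then $\rho_0(z)=(1\pm b)\rho_0(z^{\{j\}})$, where $b$ is the bias of $v_j$ given the other unstarred coordinates. We have $(\sqrt{1\pm b}-1)^2\le b^2$, and $b^2$ is at most twice the entropy deficit of that bit. Therefore $\cD_z(\sqrt{\rho_0})\le-2d'(q)\le2D/q$ for $z\sim\mu_q$.

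Encode each symbol by one value bit and $m$ auxiliary bits, the symbol being a star exactly when all its auxiliary bits are $1$. Fair bits then encode $\mu_q$. Let $\rho$ be any density on this cube, let $z$ be the random string that it encodes, and let $u$ be a function of the encoded string. Summing over all bits $e$,
\begin{equation}\label{eq:encode}
\sum_e\E\bigl[\min(\rho,\rho^{\oplus e})(u-u^{\oplus e})^2\bigr]\le6\,\cD_z(u).
\end{equation}
Indeed, the value bits contribute at most $4\cD_z(u)$, as one sees by comparing both values with the star. The auxiliary bits contribute at most $2\cD_z(u)$, because a code of a non-star is adjacent to at most one code of a star.

Taking $\rho\equiv1$ and $u=\sqrt{\rho_0}$, we see that the set of codes of $A^*$ has energy at most $12D/q$. Lemma~\ref{lem:key} and~\eqref{eq:encode} now give a random $\omega\in A^*$ such that
\begin{equation}\label{eq:omega}
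\KL(\omega\|\mu_q)\le24D/q,\qquad\Ent(u(\omega)^2)\le48\,\cD_\omega(u)\quad\text{for all }u.
\end{equation}

\smallskip\noindent\textbf{Step 2: erasures remove the large biases.}
Let each coordinate join a set $S_t$ at rate $1$, independently of the other coordinates and of $\omega$. Put $z_t=\omega^{S_t}$ for $0\le t\le t_*$, where $t_*=-\log(1-s)\ge s$. For any function $h$, let $u(\omega)=(\E_{S_t}h(\omega^{S_t})^2)^{1/2}$. Then
\begin{equation}\label{eq:lsit}
\Ent(h(z_t)^2)=\E_\omega\Ent_{S_t}(h(\omega^{S_t})^2)+\Ent(u(\omega)^2)\le49\,\cD_{z_t}(h).
\end{equation}
Here the first term is at most $\cD_{z_t}(h)$ by~\eqref{eq:lsi}, since $\Pr[j\notin S_t]\ge1/2$. For the second we used~\eqref{eq:omega} and the triangle inequality in $L^2$, which gives $\cD_\omega(u)\le\cD_{z_t}(h)$.

For $i\in[n]$ and $a\in\{0,1\}$, let $b_t=b_t^{i,a}=\Pr[\omega_i=a\mid(z_t)_{<i}]$ and $v_{i,a}=\E(b_0-\frac{1-q}2)^2$. By Pinsker's inequality and the chain rule, $\sum_{i,a}v_{i,a}\le24D/q$. Set
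\[
\zeta=\Bigl(\frac{\eta q^3}{24D}\Bigr)^{49/s},\qquad W=\{i:v_{i,a}>\zeta q^2/4\text{ for some }a\}.
\]
Then $|W|\le96D/(q^3\zeta)\le(D/\eta)^{C/s}$.

Fix $i\notin W$ and $a$. Let $\Phi(b)=(\frac12-q-b)_+^2$, $h_t=\sqrt{\Phi(b_t)}$ and $N(t)=\E h_t^2$. Jensen's inequality gives $\E(b_t-\frac{1-q}2)^2\le v_{i,a}$. Hence $N(t)\le v_{i,a}$ and $\Pr[h_t\ne0]\le\zeta$ for all $t$.

Write $N=\sum_wP(w)\Phi(M(w)/P(w))$, where $P(w)=\Pr[(z_t)_{<i}=w]$ and $M(w)=\Pr[(z_t)_{<i}=w,\ \omega_i=a]$. For $t>0$ the support of $P$ is fixed and closed under adding stars. Both $P$ and $M$ flow from $w$ to $w^{\{j\}}$ at rate $1$. Differentiating, and writing $b=b_t(z_t)$ and $b'=b_t(z_t^{\{j\}})$, we get
\[
-N'(t)=\sum_j\E\bigl[\Phi(b)-\Phi(b')-\Phi'(b')(b-b')\bigr]\ge\cD_{z_t}(h_t).
\]
The inequality follows from $\xi_+^2-\chi_+^2-2\chi_+(\xi-\chi)\ge(\xi_+-\chi_+)^2$ for real $\xi,\chi$. Since $\Pr[h_t\ne0]\le\zeta$, Jensen's inequality gives $\Ent(h_t^2)\ge N(t)\log(1/\zeta)$. Together with~\eqref{eq:lsit}, this yields $N(t_*)\le v_{i,a}\zeta^{s/49}$. Therefore
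\begin{equation}\label{eq:good}
\Pr\bigl[b_{t_*}^{i,a}<\tfrac12-2q\text{ for some $i\notin W$ and some $a$}\bigr]\le24Dq^{-3}\zeta^{s/49}=\eta.
\end{equation}

\smallskip\noindent\textbf{Step 3: the coupling.}
Put $S=S_{t_*}$ and $z=\omega^S$. Whenever $b_{t_*}^{i,a}\ge\frac12-2q$, we have
\[
\Pr[z_i=a\mid z_{<i}]=(1-s)b_{t_*}^{i,a}\ge(1-s-\eta)/2.
\]
Generate $z$ together with $z'\sim\mu_{s+\eta}$ one coordinate at a time, arranging that $z_i\preceq z_i'$ whenever this inequality holds for both values of $a$. By~\eqref{eq:good}, $z\preceq(z')^W$ with probability at least $1-\eta$. Now sample $(\omega,S)$ conditioned on $z$, and sample $(x,R)$ with the law in (i) conditioned on $x^R=z'$. Let $y$ be the lexicographically first completion of $\omega$ in $A$. Then (ii) holds, and (iii) follows from $y^S\preceq z$.
\end{proof}

\begin{corollary}\label{cor:steer}
Let $\mu$ be a product distribution on $\{0,1\}^n$, and let $0<\beta\le1/24$. There is a distribution $\lambda$, depending only on $\mu$ and $\beta$, with the following property. If $\lambda(A)\ge e^{-D}$, $D\ge1$, $0<\eta\le\beta$ and $0<s\le1/2$, then the conclusion of Proposition~\ref{prop:steer} holds with $x\sim\mu$, $R\sim\Bin(s+12\beta)$ and $|W|\le(D/\eta)^{C/\beta}$.
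\end{corollary}

\begin{proof}
Choose dyadic numbers $c_i$ with $4\beta\le c_i-(1-12\beta)\mu_i(0)\le8\beta$. Let $\lambda$ be the product distribution with $\lambda_i(0)=c_i$. Generate its $i$-th coordinate by comparing finitely many fair digits with $c_i$. Apply Proposition~\ref{prop:steer}, with parameters $\beta$ and $\eta$, to the set of digit strings that generate a point of $A$. This gives $\tilde W$ and $(\tilde x,\tilde R,\tilde y)$. Let $W$ be the set of owners of the digits in $\tilde W$, and let $y\in A$ be the point generated by $\tilde y$.

Put $z_i=a$ if all completions of block $i$ of $\tilde x^{\tilde R}$ generate $a$, and $z_i=*$ otherwise. Then $y\preceq z^W$ with probability at least $1-\eta$. The $z_i$ are independent. The comparison reads digit $j$ with probability at most $2^{1-j}$, so $\Pr[z_i=*]\le2(\beta+\eta)\le4\beta$. Hence
\[
\Pr[z_i=a]\ge\lambda_i(a)-4\beta\ge(1-12\beta)\mu_i(a).
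\]
We can therefore couple so that $z\preceq x^{R_0}$, with $x\sim\mu$ and $R_0\sim\Bin(12\beta)$ independent. Draw $S\sim\Bin(s)$ independently of everything, and enlarge $R_0\cup S$ at random to $R\sim\Bin(s+12\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bits}(a)]
Let $\beta=B(\log n)^{-2/(2r-1)}$ for a large $B=B(\eps)$. Put $\eta_\ell=2^{-\ell}\eps\beta$ and $p_\ell=\eta_1+\dots+\eta_\ell$. Let $s_1=\beta$. In the uniform case let $s_{\ell+1}=s_\ell+\eta_{\ell+1}$, so that $s_r\le2\beta$. In the general case let $s_{\ell+1}=s_\ell+12\beta$, so that $s_r\le12r\beta$. We may assume that $\beta\le1/24$ and $s_r\le1/2$, since otherwise we can take all the players.

We prove the following by induction on $\ell$, with $\log D_1=O_\eps(\beta^{-1/2})$, $D_1\ge1/\eta_1$, and $D_{\ell+1}=D_\ell^{C_1/\beta}$ for an absolute constant $C_1$.
\begin{quote}
For every $\ell$-round protocol $f$ there is a $b$ such that, with probability at least $e^{-D_\ell}$ over $T\sim\Bin(p_\ell)$,
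\begin{equation}\label{eq:ind}
\E_{S\sim\Bin(s_\ell)}I^b_{S\cup T}(f)\ge1-\eps/4-p_\ell.
\end{equation}
\end{quote}

For $\ell=1$, use Theorem~\ref{thm:core} with $\gamma=\beta$ and $\log k=C_\eps\beta^{-1/2}$. It gives $J^b_{\beta,k}(f)\ge1-\eps/4$ for some $b$. The set $T$ contains the corresponding $U$ with probability at least $\eta_1^k$, so we take $D_1=k\log(1/\eta_1)$.

Let $f$ have $\ell+1$ rounds, and write $\eta=\eta_{\ell+1}$. In the uniform case let $\lambda$ be uniform. Otherwise take $\lambda$ from Corollary~\ref{cor:steer}, applied to the first-round distribution. The induction hypothesis assigns a target to each $f_y$. Let $b$ be a target that is assigned with $\lambda$-probability at least $1/2$, and let $A_T$ be the set of $y$ for which $f_y$ satisfies~\eqref{eq:ind}. Then $\E_T\lambda(A_T)\ge e^{-D_\ell}/2$. So with probability at least $e^{-D_\ell}/4$ we have $\lambda(A_T)\ge e^{-D_\ell}/4$.

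For such a $T$, apply Proposition~\ref{prop:steer} or Corollary~\ref{cor:steer} to $A_T$, with $s=s_\ell$ and $D=D_\ell+2$. By~\eqref{eq:recursion} and properties (i)--(iii),
\[
\E_{R\sim\Bin(s_{\ell+1})}I^b_{R\cup T\cup W}(f)\ge\E_{y,S}I^b_{S\cup T}(f_y)-\eta\ge1-\eps/4-p_{\ell+1}.
\]
An independent $T'\sim\Bin(\eta)$ contains $W$ with probability $\eta^{|W|}$, and $T\cup T'$ is stochastically dominated by $\Bin(p_{\ell+1})$. Since $1/\eta\le2D_\ell$,
\[
D_\ell+2+\bigl((D_\ell+2)/\eta\bigr)^{C/\beta}\log(1/\eta)\le D_\ell^{C_1/\beta}.
\]
This completes the induction.

For large $B$ we have $\log D_r=O_\eps(\beta^{-1/2})(C_1/\beta)^{r-1}\le\frac12\log n$. Also $\beta\ge B/\log^2n$, so Chernoff's bound gives $\Pr[|T|>2\beta n]\le e^{-\beta n/3}<e^{-D_r}$. Fix a set $T$ with $|T|\le2\beta n$ that satisfies~\eqref{eq:ind} for $\ell=r$. The average failure probability over $S$ is at most $\eps/2$. Hence some $S$ with $|S|\le2s_rn$ has $I^b_{S\cup T}(f)\ge1-\eps$.
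\end{proof}

\subsection{Matching Protocols}

Following~\cite{RZ,Feige}, we select smaller and smaller committees, and let the last committee flip the coin. Call a set $A$ of message vectors \emph{$\beta$-remote} if $I_S^1(1_A)\le n^{-2}$ for all $|S|\le\beta n$.

\begin{lemma}\label{lem:committee}
Suppose that $Q$ sets, each $\beta$-remote, cover the space of message vectors, and let $\log^2(2Q)\le m\le n$. Then one round suffices to select $m$ players so that the following holds. Against any coalition of size at most $\beta n$, with probability at least $1-1/n$, at most a $\beta+m^{-1/4}$ fraction of the selected players are corrupt.
\end{lemma}

\begin{proof}
Assign an independent random $m$-subset of $[n]$ to each of the $Q$ sets. For a fixed coalition, each subset has too many corrupt players with probability at most $e^{-2\sqrt m}$, by Hoeffding's inequality. The probability that at least $n$ of them do is at most $(Qe^{-2\sqrt m})^n<2^{-n}$. Fix an assignment in which every coalition has fewer than $n$ such subsets. The protocol selects the subset assigned to the first set that contains the message vector. It fails with probability at most $n\cdot n^{-2}$.
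\end{proof}

The first cover below is Feige's lightest bin~\cite{Feige}. The second consists of translates of a random CNF. Such formulas were used by Bourgain, Kahn and Kalai~\cite{BKK} to construct sets that are hard for coalitions to reach.

\begin{lemma}\label{lem:cover}
For large $n$ and $\beta\le1/10$, there is a cover by $Q$ sets, each $\beta$-remote, with
\begin{itemize}
\item[(a)] $\log Q=O(\log^2n)$, if messages may be long;
\item[(b)] $\log Q=O(n^{3\beta}\log n)$, if each message is one fair bit.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Each player picks one of $B=\lfloor n/(6\log n)\rfloor$ bins uniformly. For each bin and each set $Z$ of at most $n/B$ players, take the event that exactly the players in $Z$ pick that bin. These events cover the space. To reach one of them, a coalition needs at least $n/2$ specified honest players to avoid the bin, which has probability at most $n^{-3}$.

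(b) Let $w=\lceil\log_{3/2}n\rceil$ and $N=\lceil2^{w+1}(1-\beta)^{-w}\log(16n^2)\rceil$. Let $A$ be the set of points that satisfy $N$ independent clauses, each made of $w$ independent uniform literals.

Fix $|S|\le\beta n$. A clause \emph{blocks} $x$ if it avoids $S$ and $x$ falsifies it. This has probability $p=((1-|S|/n)/2)^w$. Call two points \emph{far} if they agree on at most $2/3$ of the coordinates outside $S$. A clause blocks both of two far points with probability at most $p(2/3)^w\le p/n$. So it blocks at least one of $n$ pairwise far points with probability at least $np/2$.

Let $Y$ be the probability, given $A$, that $n$ independent uniform points are pairwise far and that $S$ can move each of them into $A$. Then $\E Y\le e^{-Nnp/2}\le(16n^2)^{-n}$. On the other hand, if $I_S^1(1_A)>n^{-2}$, then $Y\ge(n^{-2}-ne^{-\Omega(n)})^n\ge(2n^2)^{-n}$. By Markov's inequality and a union bound over $S$, the set $A$ is $\beta$-remote with probability at least $1-4^{-n}$.

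The expected measure of $A$ is $(1-2^{-w})^N\ge\exp(-O(n^{3\beta}\log n))$, because $(1-\beta)^{-w}\le2n^{3\beta}$. This is much larger than $4^{-n}$. So some $\beta$-remote set has measure $\alpha\ge\exp(-O(n^{3\beta}\log n))$. Its translates are also $\beta$-remote, and $\lceil n/\alpha\rceil$ random translates cover the cube with positive probability.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:bits}(b) and~\ref{thm:long}(b)]
Put $\alpha=(1/2-\eps)/3$. We use the theorem of Ajtai and Linial~\cite{AL} (see also~\cite{IV}): there is $c_0=c_0(\alpha)>0$ such that for every $m\ge2$, some function of $m$ fair bits has $I_S^b\le1/2+\alpha$ for both $b$ and all $|S|\le c_0m/\log^2m$.

Let $\beta$ be sufficiently small in terms of $\eps$, and put $m_1=\lfloor\exp(\sqrt{c_0/(2\beta)})\rfloor$. Define
\[
m_{j+1}=\lfloor m_j^{1/(24\beta)}\rfloor\ \text{ for bits},\qquad m_{j+1}=\lfloor\exp(m_j^{1/5})\rfloor\ \text{ for long messages}.
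\]
On any committee whose size is in $(m_j,m_{j+1}]$, Lemma~\ref{lem:cover} with parameter $2\beta$ gives a cover with $\log^2(2Q)\le m_j$. Indeed, the left side is $O(m_j^{1/2}\beta^{-2}\log^2m_j)$ for bits, and $O(m_j^{4/5})$ for long messages. So Lemma~\ref{lem:committee} reduces the committee to size $m_j$ in one round.

We have $\sum_jm_j^{-1/4}\le\beta$ and $\sum_j1/m_j\le\alpha$. Suppose that $n\le m_r$ and that at most $\beta n$ players are corrupt. Within $r-1$ rounds we reach a committee of size at most $m_1$. With probability at least $1-\alpha$, at most a $2\beta$ fraction of it is corrupt. This committee applies the Ajtai--Linial function, and the coalition succeeds with probability at most $1/2+2\alpha<1-\eps$.

It remains to ensure that $n\le m_r$. For bits, $\log m_r\ge\Omega_\eps(\beta^{-1/2})(25\beta)^{-(r-1)}$, so $\beta=c_\eps(\log n)^{-2/(2r-1)}$ works. For long messages, $m_{j+1}^{1/10}\ge\exp(m_j^{1/10})$, and hence $\log^{(r)}m_r\ge\frac1{10}\log m_1=\Omega_\eps(\beta^{-1/2})$. So $\beta=c_\eps/(\log^{(r)}n)^2$ works.
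\end{proof}

\section{Concluding Remarks and Open Problems}\label{sec:end}

\begin{itemize}
\item For biased bits and growing $r$, the two parts of Theorem~\ref{thm:bits} differ by a factor of $r$. In that model our results place the number of rounds needed for linear resilience between $\Omega(\log\log n/\log\log\log n)$ and $O(\log\log n)$. We do not know whether biased bits can save more than a constant factor.

\item The protocols of Theorem~\ref{thm:bits}(b) come from the probabilistic method. It would be useful to have an efficiently computable one-bit protocol with linear resilience and $O(\log\log n)$ rounds.

\item For small fixed $\eps$, Theorem~\ref{thm:range} is tight when $M$ is constant and when $M=2n$. The correct dependence on $M$ between these extremes is open.
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{AL} M. Ajtai and N. Linial. The influence of large coalitions. \emph{Combinatorica} 13 (1993).
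\bibitem{BL} M. Ben-Or and N. Linial. Collective coin flipping. \emph{Advances in Computing Research} 5 (1989).
\bibitem{BKK} J. Bourgain, J. Kahn and G. Kalai. Influential coalitions for Boolean functions I: Constructions. \emph{Theory of Computing} 20(4) (2024).
\bibitem{BKKKL} J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson and N. Linial. The influence of variables in product spaces. \emph{Israel J. Math.} 77 (1992).
\bibitem{CG} E. Chattopadhyay and M. Gurumukhani. A resolution of Friedgut's conjecture on influential coalitions. arXiv:2609.16401 (2026).
\bibitem{CGRS} E. Chattopadhyay, M. Gurumukhani, N. Ringach and R. Servedio. Improved bounds for coin flipping, leader election, and random selection. \emph{STOC} 2026. arXiv:2504.01856.
\bibitem{DS} P. Diaconis and L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6 (1996).
\bibitem{FS} D. Falik and A. Samorodnitsky. Edge-isoperimetric inequalities and influences. \emph{Combin. Probab. Comput.} 16 (2007).
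\bibitem{Feige} U. Feige. Noncryptographic selection protocols. \emph{FOCS} 1999.
\bibitem{FHHHZ} Y. Filmus, L. Hambardzumyan, H. Hatami, P. Hatami and D. Zuckerman. Biasing Boolean functions and collective coin-flipping protocols over arbitrary product distributions. \emph{ICALP} 2019. arXiv:1902.07426.
\bibitem{F04} E. Friedgut. Influences in product spaces: KKL and BKKKL revisited. \emph{Combin. Probab. Comput.} 13 (2004).
\bibitem{F26} E. Friedgut. Small influential coalitions in $[0,1]^n$ via the junta theorem. arXiv:2610.03086 (2026).
\bibitem{Gross} L. Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97 (1975).
\bibitem{IV} P. Ivanov and E. Viola. Resilient functions: optimized, simplified, and generalized. Preprint (2024).
\bibitem{KKL} J. Kahn, G. Kalai and N. Linial. The influence of variables on Boolean functions. \emph{FOCS} 1988.
\bibitem{Rothaus} O. Rothaus. Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators. \emph{J. Funct. Anal.} 42 (1981).
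\bibitem{RSZ} A. Russell, M. Saks and D. Zuckerman. Lower bounds for leader election and collective coin-flipping in the perfect information model. \emph{SIAM J. Comput.} 31 (2002).
\bibitem{RZ} A. Russell and D. Zuckerman. Perfect information leader election in $\log^*n+O(1)$ rounds. \emph{J. Comput. System Sci.} 63 (2001).
\bibitem{SV} M. Santha and U. Vazirani. Generating quasi-random sequences from semi-random sources. \emph{J. Comput. System Sci.} 33 (1986).
\end{thebibliography}

\end{document}
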